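\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\wn}[1]{[\![#1]\!]}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{algorithm}[lemma]{Algorithm}
\newcommand{\step}[1]{\par\smallskip{\bf Step~#1.}\quad}

\title{Exponentially convergent adaptive $hp$-FEM\\ for quasilinear problems on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
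We consider the strongly monotone Dirichlet problem $-\diver(\mu(|\nabla u|^2)\nabla u)=f$ on an arbitrary Lipschitz polyhedron in $\R^3$, where $f$ is analytic and $\mu$ is analytic and saturates at infinity. We prove that an adaptive anisotropic $hp$-FEM with one Picard step per mesh converges exponentially. With exact integration, accuracy $\eps$ costs only a power of $|\log\eps|$. No smallness of the data and no property of the solution is assumed. The core is a regularity theorem: up to an error $\eps$, the solution is analytic along each edge on polylogarithmically many intervals, which depend on the solution.
\end{abstract}
\maketitle

\section{Introduction}

For strongly monotone problems, adaptive finite element methods of fixed polynomial degree are by now well understood. Optimal algebraic rates were proved in~\cite{gmz} for exact Galerkin solutions and in~\cite{ghps} for Picard iterates. They also hold with respect to the total cost~\cite{ghps21,hpsv,hpw}, and they have very recently been extended to every fixed degree~\cite{fg,blp}. These results compare the algorithm with the best shape-regular meshes. The resulting cost for accuracy $\eps$ is a power of $1/\eps$.

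For linear problems with analytic data, much more is possible. Solutions on polyhedra are analytic in anisotropically weighted spaces~\cite{gb,cdn}, and $hp$-FEM on geometric meshes converges exponentially~\cite{ssw,ss}. Analytic regularity or exponential convergence is also known for the Navier--Stokes equations and for semilinear equations in polygons~\cite{ms,hhsw}, where the nonlinearity is of lower order. For gradient nonlinearities, $hp$-methods are studied in~\cite{cw,ch}, and exponential convergence is observed numerically in~\cite{ch}. The regularity theory near corners and edges, e.g., \cite{tolksdorf,abns}, is of finite order. We know of no proof of exponential convergence for such problems on polyhedra. The present work gives one.

Let $\Omega\subset\R^3$ be a bounded Lipschitz polyhedron, and let $f$ be real analytic in a neighborhood of $\overline\Omega$. We seek $u\in H^1_0(\Omega)$ with
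\begin{equation}\label{eq:pde}
-\diver A(\nabla u)=f\quad\text{in }\Omega,\qquad\text{where}\quad A(\xi):=\mu(\xi\cdot\xi)\,\xi .
\end{equation}
The function $\mu:[0,\infty)\to\R$ has the following two properties.
\begin{itemize}
\item[\bf(M1)] \textbf{Strong monotonicity and Lipschitz continuity:} There are $0<\alpha\le L$ with $\alpha\le\mu(t)+2t\mu'(t)\le L$ for all $t\ge0$.
\item[\bf(M2)] \textbf{Analyticity and saturation:} There are $\mu_\infty,\delta_0>0$ such that $\mu$ extends holomorphically to $\{t\in\C:\dist(t,[0,\infty))<\delta_0(1+|t|)\}$, with $|\mu(t)-\mu_\infty|\le\delta_0^{-1}(1+|t|)^{-\delta_0}$.
\end{itemize}
By (M1), problem~\eqref{eq:pde} has a unique solution. Both nonlinearities from the experiments of~\cite{ghps}, namely $2+(1+t)^{-1/2}$ and $1+\arctan t$, satisfy (M1)--(M2). We construct an adaptive algorithm whose output $u_{hp}$ satisfies
\begin{equation}\label{eq:goal}
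\|\nabla(u-u_{hp})\|_{L^2(\Omega)}\le C\exp(-b\,{\rm work}^{\kappa})\qquad\text{for some }C,b,\kappa>0 .
\end{equation}
As in~\cite{ghps}, integrals are assumed to be evaluated exactly. We do not determine the best $\kappa$, and the algorithm is designed for a short analysis rather than for practical use.

The following heuristic explains the difficulty. Let $z$ be the coordinate along a re-entrant edge and $r$ the distance to it. One expects $|\nabla u|\approx|h(z)|\,r^{\lambda-1}$ with $\lambda<1$ and an edge intensity $h$. The coefficient $\mu$ then passes from $\mu(0)$ to $\mu_\infty$ across the surface $r\approx|h(z)|^{1/(1-\lambda)}$. This surface pinches onto the edge at the zeros of $h$. There, one cannot expect the analyticity in $z$ on which the linear theory rests. The zeros depend on the solution, and since $h$ need not be analytic, they could accumulate.

Our main observation is that an intensity of small size $M$ is holomorphic up to an error $M^{1+c}$. This superlinear gain permits an induction with $\OO(\log|\log\eps|)$ generations. By Rouch\'e's theorem, a suitably weighted number of zeros grows at most by a fixed factor per generation.

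\medskip
{\bf Outline of work.}\quad Section~\ref{sec:alg} contains the algorithm and the main results. Section~\ref{sec:cones} collects elliptic estimates. Section~\ref{sec:growth} shows that the gradient is nondegenerate wherever it is large. Section~\ref{sec:ext} extends solutions holomorphically along an edge. Section~\ref{sec:zeros} carries out the induction and proves the regularity result (Theorem~\ref{thm:reg}). Sections~\ref{sec:approx} and~\ref{sec:conv} deduce exponential approximability and~\eqref{eq:goal}.

\medskip
{\bf General notation.}\quad The constants $C,c>0$ and those hidden in $\lesssim$ and $\simeq$ depend only on the data and on the initial triangulation. They never depend on a scale or an accuracy. We write $\|\cdot\|:=\|\cdot\|_{L^2(\Omega)}$ and $\mu_0:=\mu(0)$. The union of the closed edges of $\Omega$ is $\Sigma$. Complex discs are denoted by $D(z,R)$ and $D_R:=D(0,R)$.

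\section{Discretization and adaptive algorithm}\label{sec:alg}

\subsection{Meshes and discrete spaces}
Fix a conforming triangulation of $\Omega$ and subdivide it barycentrically. Each resulting tetrahedron $T$ has as vertices a vertex $x_0$, an edge midpoint $x_1$, a face barycenter $x_2$, and a cell barycenter $x_3$. We use the collapsed coordinates~\cite{duffy}
\[
F_T(y):=x_0+y_1(x_1-x_0)+y_1y_2(x_2-x_1)+y_1y_2y_3(x_3-x_2),\qquad y\in[0,1]^3 .
\]
They agree on common faces. For $\widehat v:=v\circ F_T$, we have
\begin{equation}\label{eq:duffy}
|\nabla v|\simeq|\partial_1\widehat v|+\frac{|\partial_2\widehat v|}{y_1}+\frac{|\partial_3\widehat v|}{y_1y_2},\qquad dx\simeq y_1^2y_2\,dy .
\end{equation}
A \emph{dyadic partition} arises from $[0,1]$ by bisections. A dyadic interval of length $2^{-j}$ has \emph{level} $j$. Let $\GG_n$ be the partition with nodes $0,2^{-n},2^{1-n},\dots,1$.

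Let $n\ge4$, and let $\PP$ be a dyadic partition. The space $\XX_n(\PP)$ consists of all continuous $v\in H^1_0(\Omega)$ such that each $\widehat v$ is a polynomial of degree $\le n$ in each variable on all boxes $S\times S'\times[0,1]$ with $S\in\PP$ and $S'\in\GG_n$. This is an $hp$-space on a mesh without hanging nodes, and $\dim\XX_n(\PP)\lesssim n^4\,\#\PP$. Only $\PP$, the partition along the edges, will be adapted.

Suppose that all levels in $\PP$ are at most $n$. We obtain $\PP^\sharp$ by bisecting, as long as possible, each interval of level $<n$ which contains a node of $\PP$. Then $\#\PP^\sharp\le2n\,\#\PP$, and the levels of neighbors in $\PP^\sharp$ differ at most by one. Refining $\PP$ refines $\PP^\sharp$.

For a dyadic interval $S$, let $\Omega_S:=\bigcup_TF_T(S\times[0,1]^2)$. For a vector field $\sigma$, put
\[
\osc(S,\sigma):=\min_\tau\|\sigma-\tau\|_{L^2(\Omega_S)},
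\]
where each $\tau\circ F_T$ has degree $\le n-4$ in each variable on all $S\times S'\times[0,1]$ with $S'\in\GG_n$.

\subsection{Adaptive algorithm}
We combine the Picard iteration of~\cite{cw,ghps} with a search in the dyadic tree, which is related to thresholding in tree approximation~\cite{bd}.

\begin{algorithm}\label{alg}
\textsc{Input:} An integer $n\ge4$. Put $\PP_0:=\{[0,1]\}$ and $u_0:=0$.\\
\textsc{Adaptive loop:} For $\ell=0,\dots,n^7-1$, do the following.
\begin{itemize}
\item[\rm(i)] Put $\MM_0:=\{[0,1]\}$. For $j=1,\dots,n-1$, consider the halves $S$ of the intervals in $\MM_{j-1}$. Let $\MM_j$ consist of the $n^7$ halves with the largest $\osc(S,A(\nabla u_\ell))$, or of all halves if there are fewer.
\item[\rm(ii)] Let $\PP_{\ell+1}$ be the coarsest dyadic refinement of $\PP_\ell$ in which all intervals of $\MM_0,\dots,\MM_{n-1}$ have been bisected.
\item[\rm(iii)] Find $w_\ell\in\XX_n(\PP_{\ell+1}^\sharp)$ with $\int_\Omega\nabla w_\ell\cdot\nabla v=\int_\Omega(fv-A(\nabla u_\ell)\cdot\nabla v)$ for all $v\in\XX_n(\PP_{\ell+1}^\sharp)$. Put $u_{\ell+1}:=u_\ell+(\alpha/L^2)\,w_\ell$.
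\end{itemize}
\textsc{Output:} $u_{hp}:=u_{n^7}$.
\end{algorithm}

\subsection{Main results}
The first theorem states that exponential convergence is possible.

\begin{theorem}\label{thm:approx}
Suppose {\rm(M1)--(M2)}. There are $C,C_0,b>0$ such that, for every integer $k\ge2$, some dyadic partition $\PP^\star$ with $\#\PP^\star\le Ck^{C_0}$ and levels at most $2k$ satisfies
\[
\min_{v\in\XX_n(\PP^\star)}\|\nabla(u-v)\|+\Big(\sum_{S\in\PP^\star}\osc(S,A(\nabla u))^2\Big)^{1/2}\le Ce^{-bk}\qquad\text{for all }n\ge Ck .
\]
\end{theorem}

The second theorem states that the algorithm achieves it.

\begin{theorem}\label{thm:main}
Suppose {\rm(M1)--(M2)}. There are $C,b,\kappa>0$ such that the output of Algorithm~\ref{alg} satisfies $\|\nabla(u-u_{hp})\|\le C\exp(-b\,n^\kappa)$ for all $n\ge4$.
\end{theorem}

Since $\#\PP_\ell\lesssim n^{15}$, the algorithm solves polynomially many linear systems of polynomial size in $n$. It also needs polynomially many integrals over mapped boxes. Their integrands are $|A(\nabla u_\ell)|^2$ and products of $f$ or $A(\nabla u_\ell)$ with polynomials in $y$. If each integral has polynomial cost in $n$, then so has the algorithm. Hence Theorem~\ref{thm:main} yields~\eqref{eq:goal} with a smaller $\kappa$.

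\section{Elliptic estimates in cones}\label{sec:cones}

\subsection{The flux}
For real $\xi$, the matrix $DA(\xi)$ is symmetric with spectrum in $[\alpha,L]$. By (M2) and Cauchy's estimates, there is $c_0>0$ such that $A$ is holomorphic and Lipschitz continuous on
\[
\mathcal D:=\{\xi+\xi':\xi\in\R^3,\ \xi'\in\C^3,\ |\xi'|<c_0(1+|\xi|)\},
\]
with $|D^jA(\xi)|\lesssim(1+|\xi|)^{1-j}$ for $j\le3$. The remainder $B(\xi):=A(\xi)-\mu_0\xi$ vanishes to third order at zero. For all sufficiently small $\beta>0$ and real $\xi$,
\begin{equation}\label{eq:flux}
|DA(\xi)-\mu_0I|\lesssim|\xi|^\beta,\qquad|DA(\xi)-\mu_\infty I|\lesssim(1+|\xi|)^{-\beta}.
\end{equation}

\subsection{Cones and scaling}
Near a point $x_0\in\Sigma$, the domain coincides with $x_0+\CC$. Here $\CC$ is a vertex cone or a wedge of opening $\ne\pi$, and only finitely many cones occur. Put $\CC_R:=\CC\cap\{|x|<R\}$. We write $r=r(x)$ for the distance to the edges of the domain at hand. In a wedge, we use coordinates $x=(x',z)$ with $r=|x'|$ and the cylinders $Q_R:=\CC\cap\{r<R,\ |z|<R\}$.

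All solutions of local equations are understood to be $H^1$ functions which vanish on $\partial\CC$. The word \emph{solution} alone refers to $-\diver A(\nabla u)=f$. \emph{Rescaling} about $x_0$ by $R$ replaces $u$ and $f$ by $u(x_0+R\,\cdot)/R$ and $Rf(x_0+R\,\cdot)$. This preserves the equation and the values of the gradient. Bounds on $|f|$ always include its holomorphic extension to the complex ball of radius $20$. The rescaled load satisfies $|f|\lesssim R$, and we only use scales $R\le1$ at which $|f|\le1$.

Fix a smooth $\theta:[0,\infty)\to[0,1]$ with $\theta=0$ on $[0,1/2]$ and $\theta=1$ on $[1,\infty)$. In a wedge, the \emph{truncated flux} is
\[
A_\rho(\xi):=\mu_0\xi+\theta(r/\rho)B(\xi)\quad\text{for }\rho>0,\qquad A_0:=A .
\]
It depends on $x'$ but not on $z$, and it has the same ellipticity constants as $A$.

\subsection{Classical estimates}
Let $W_x$ be the part of the domain within distance $c\,r(x)$ of $x$, with $c$ so small that a fixed multiple of this ball sees at most one flat face. For a small $\nu\in(0,1/2)$, define
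\[
\wn{g}(x):=\sup_{W_x}|g|+r(x)^\nu[g]_{C^{0,\nu}(W_x)},\qquad\wn{v}_1:=|v|/r+\wn{\nabla v}.
\]
The letter $\ba$ denotes a measurable symmetric matrix field with spectrum in $[\alpha,L]$. The \emph{slope} $s(R)$ of a function $v$ is the root mean square of $|\nabla v|$ over $\CC_R$. Besides Caccioppoli's inequality, we use the following facts.
\begin{itemize}
\item[\bf(E1)] \textbf{De Giorgi--Nash estimate}~\cite[Ch.~8]{gt}\textbf{:} If $-\diver(\ba\nabla v)=f$ on $\CC_R$, then $|v|\lesssim(Rs(R)+R^2\sup|f|)(r/R)^\nu$ on $\CC_{3R/4}$.
\item[\bf(E2)] \textbf{Gradient estimates}~\cite[Ch.~8, 13, 15]{gt}\textbf{:} If $-\diver A_\rho(\nabla v)=f$, then $\wn{\nabla v}\lesssim r^{-1}\sup|v|+r\sup|f|$, with suprema over a slightly enlarged $W_x$. Faces are handled by odd reflection. The same bound, with the additional term $\sup\wn G$, holds if $-\diver(\ba\nabla v+G)=f$ and $\wn\ba\lesssim1$.
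\item[\bf(E3)] \textbf{Analyticity}~\cite{morrey,friedman}\textbf{:} Let $-\diver\widetilde A(\nabla v)=\widetilde f$ on the unit ball, or on the unit half ball with $v=0$ on the flat part. Suppose that $\widetilde A$ is uniformly elliptic and that $v$ is bounded in $C^{1,\nu}$. Suppose that $\widetilde A$ and $\widetilde f$ are holomorphic and bounded on complex neighborhoods of fixed width of the range of $\nabla v$ and of the ball, respectively. Then $v$ extends holomorphically to a neighborhood of the (half) ball of radius $1/2$. Its width and the bound depend only on the stated quantities.
\end{itemize}
Note that $u$ solves a linear equation with $\ba=\mu(|\nabla u|^2)I$. Hence (E1)--(E2) give
\begin{equation}\label{eq:dg}
\wn{v}_1\lesssim(s(R)+R\sup|f|)\,(r/R)^{\nu-1}\quad\text{on }\CC_{R/2}
\end{equation}
for solutions $v$, and also for linear equations with $\wn\ba\lesssim1$. In particular, $|\nabla u|\lesssim r^{\nu-1}$ on $\Omega$. We fix $\beta\in(0,1)$ such that~\eqref{eq:flux} holds and
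\begin{equation}\label{eq:beta}
(1+\beta)(1-\nu)\le1-\nu/2,\qquad\beta\,|\lambda-1|\le\nu/2\quad\text{for all edges},
\end{equation}
where $\lambda$ is $\pi$ divided by the opening.

\subsection{Comparison with harmonic functions}
Let $\varphi$ be the positive homogeneous harmonic function on $\CC$ which vanishes on $\partial\CC$ and has slope $s(1)=1$. Let $\lambda$ be its degree, and let $\lambda_2>\lambda$ be the next degree of homogeneity. Comparison with the second eigenvalue of the full sphere shows $\lambda_2>1$. In a wedge, $\varphi$ is a multiple of $r^\lambda\sin(\lambda\arg x')$ with $1/2<\lambda\ne1$. By Euler's identity and Hopf's lemma, $\nabla\varphi\ne0$ on $\overline\CC$ away from the edges.

Given $v$, rescale it by $2^{-k}$ and split the result as $p_k\varphi+v_k$ with $\nabla v_k\perp\nabla\varphi$ in $L^2(\CC_1)$. Let $e_k$ be the slope of $v_k$ on $\CC_1$. Then $s_k:=s(2^{-k})$ satisfies $s_k^2=p_k^2+e_k^2$ and $s_{k+1}\le3s_k$. We call $v$ \emph{$\eta$-dominated} at scale $2^{-k}$ if $e_k\le\eta|p_k|$.

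Suppose that $-\Delta v=\diver G+g$ on $\CC_{2^{-k}}$. Let $\eps_k$ be the root mean square of $|G|$ there, plus $2^{-k}\sup|g|$. We follow Campanato's method. The harmonic function with the boundary values of $v$ differs from $v$ by a function of slope $\OO(\eps_k)$. Its homogeneous components have orthogonal gradients on every $\CC_R$. Therefore
\begin{equation}\label{eq:rec}
p_{k+1}=2^{1-\lambda}p_k+\OO(\eps_k),\qquad e_{k+1}\le2^{1-\lambda_2}e_k+C\eps_k,\qquad s_{k+1}\le2^{1-\lambda}s_k+C\eps_k .
\end{equation}
For a solution, we may compare $A$ with $\mu_\infty\xi$ or with $\mu_0\xi$. Put $f_k:=2^{-k}\sup|f|$. By~\eqref{eq:flux}--\eqref{eq:beta}, the recursion~\eqref{eq:rec} then holds with either of the bounds
\begin{equation}\label{eq:eps}
\eps_k\lesssim s_k^{1-\beta}+f_k,\qquad\eps_k\lesssim(s_{k-1}+f_k)^{1+\beta}+f_k .
\end{equation}
We record two consequences.
\begin{itemize}
\item[\bf(D1)] \textbf{Persistence:} If $\eps_k/s_k$ is sufficiently small in terms of $\eta\in(0,1)$, then $\eta$-domination passes from $k$ to $k+1$. This follows from~\eqref{eq:rec} and $\lambda_2>\lambda$.
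\item[\bf(D2)] \textbf{Nondegeneracy:} Let $\tau>0$, and let $\eta$ be sufficiently small in terms of $\tau$. If a solution is $\eta$-dominated at scale $R=2^{-k}$ and $f_k\lesssim s_k$, then $\wn u_1\simeq|\nabla u|\simeq s_k$ on $\CC_{R/2}\cap\{r\ge\tau R\}$. Indeed, after rescaling, $u/p_k-\varphi$ is bounded in $C^{1,\nu}$ there and is $\OO(\eta)$ in $H^1$. Hence it is small in $C^1$.
\end{itemize}

\subsection{Weighted linear estimates}
A coefficient $\ba$ on $Q_4$ satisfies the \emph{Dini condition} if, for all dyadic $R\le4$, there are $\mu_R\in\{\mu_0,\mu_\infty\}$ and $d_R\ge0$ with
\begin{equation}\label{eq:dini}
|\ba-\mu_RI|\le d_R\,(R/r)^{\nu/2}\quad\text{for }r\le R,\qquad\sum_Rd_R\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:green}
Let $Q\in\{Q_4,Q_5\}$, and let $v\in H^1_0(Q)$ solve $\diver(\ba\nabla v+G)=0$. For dyadic $R$, put $g_R:=R\sup_{R\le r\le2R}|G|$.
\begin{itemize}
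\item[\rm(i)] We have $|v|\lesssim\sum_Rg_R$.
\item[\rm(ii)] Suppose that $Q=Q_4$, that $\ba$ satisfies $\wn\ba\lesssim1$ and~\eqref{eq:dini}, and that $G=0$ outside $Q_3$. Then $|v|\lesssim\sum_Rg_R\min\{(r/R)^\lambda,(R/r)^\nu\}$ on $Q_{7/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii), let $\diver(\ba\nabla w)=0$ on a ball of dyadic radius $R$ about an edge point. By~\eqref{eq:dg} and~\eqref{eq:dini}, the recursion~\eqref{eq:rec} holds with $\eps_k\lesssim d_{2^{-k}}s_{k-1}$. The discrete Gronwall lemma bounds $2^{k(\lambda-1)}s_k$. Hence $|w|\lesssim(r/R)^\lambda\sup|w|$ on the cross-section through the center.

The Green's function satisfies $0\le\Gamma(x,y)\lesssim d^{-1}$ with $d:=|x-y|$; see~\cite{lsw}. We apply the preceding bound in $x$ and the boundary H\"older estimate in $y$, both on balls of radius $\simeq d$. This yields
\[
\Gamma(x,y)\lesssim d^{-1}\min\{1,r(x)/d\}^\lambda\min\{1,r(y)/d\}^\nu .
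\]
In case (i), the same holds without the middle factor. Now use Caccioppoli's inequality on balls of radius $c\min\{R,d\}$ and sum along the edge. In case (ii), we obtain
\[
\int_{R\le r(y)\le2R}|\nabla_y\Gamma(x,y)|\,dy\lesssim R\min\{(r(x)/R)^\lambda,(R/r(x))^\nu\}.
\]
In case (i), the bound is $\OO(R)$. Green's representation formula gives the claims.
\end{proof}

\section{Growth of the gradient near edges and vertices}\label{sec:growth}

A slope can only become large through the first mode $\varphi$.

\begin{lemma}\label{lem:large}
For all $S_0>0$ and $\eta\in(0,1)$, there is $S_1$ with the following property. If a solution on $\CC_1$ has $s_0\le S_0$ and $s_k\ge S_1$, then $\lambda\le1$, and the solution is $\eta$-dominated at scale $2^{-k}$.
\end{lemma}

\begin{proof}
Let $\Theta\ge S_0$ be large in terms of $\eta$, and put $S_1:=7\Theta/\eta$. Let $j<k$ be the last index with $s_j\le\Theta$. Then $s_{j+1}\le3\Theta$, and $\eps_i\lesssim\Theta^{-\beta}s_i$ for $j<i\le k$. If $\lambda>1$, these $s_i$ decrease by~\eqref{eq:rec}, which is a contradiction. Suppose that domination fails at $k$. By (D1), it fails for all $j<i\le k$, so that $s_i\le2e_i/\eta$. Since $\lambda_2>1$, these $e_i$ decrease. This gives the contradiction $s_k\le6\Theta/\eta$.
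\end{proof}

At an edge, the slope cannot stay of order one over many scales.

\begin{lemma}\label{lem:middle}
Let $\CC$ be a wedge.
\begin{itemize}
\item[\rm(i)] For all $\delta,S>0$, there is $K\ge1$ with the following property. If a solution on $\CC_K$ with $|f|\le1/K$ has $s(R)\le S$ for all $R\in[1/K,K]$, then $s(1)<\delta$.
\item[\rm(ii)] Let $\lambda>1$ and $\gamma_0:=\min\{1,\lambda-1\}/2$. A solution on $\CC_1$ with $s(1)\le S_0$ satisfies $s(R)\le C(S_0)R^{\gamma_0}$ for all $R\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (i) fails. By~\eqref{eq:dg}, a sequence of counterexamples converges in $H^1_{\rm loc}(\overline\CC)$. The limit $U$ solves $\diver A(\nabla U)=0$ on $\CC$, has $s(1)\ge\delta$, and has $s(R)\le S$ for all $R>0$. Its difference quotients in $z$ solve linear equations and vanish on $\partial\CC$. Caccioppoli's inequality and (E1) give $|\partial_zU|\lesssim S(r/R)^\nu$ for all large $R$. Thus $U$ depends only on $x'$, and $\nabla U$ is bounded by~\eqref{eq:dg}.

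The odd reflection of $U$ across a face is a solution and hence smooth. With $\ba=DA(\nabla U)$, it follows that the field $\sum_j\partial_jU\,\ba\nabla\partial_jU$ is tangential on the faces. Test $\diver(\ba\nabla\partial_jU)=0$ with $\chi^2\partial_jU$ and sum over $j$. This gives $\int\chi^2|D^2U|^2\,dx'\lesssim S^2\int|\nabla\chi|^2\,dx'$ for all radial cut-offs $\chi$ which vanish near $0$ and $\infty$. Logarithmic cut-offs show $D^2U=0$. Since $U$ vanishes on two non-collinear rays, $U=0$. This is a contradiction.

In (ii), all slopes are bounded by Lemma~\ref{lem:large}. By (i), they are below any given $\delta$ after a bounded number of scales. From then on, $s_{k+1}\le2^{1-\lambda}s_k+C\delta^\beta s_{k-1}+C2^{-k}$. For small $\delta$, this proves the claim.
\end{proof}

Fix $0<\gamma\le1/4$ such that $\gamma\le\gamma_0/(\lambda-1)$ for all edges with $\lambda>1$, and $3\gamma/2<2\lambda-1$ for all edges with $\lambda<1$. A solution in a wedge is \emph{$m$-tame} on a set if, on that set,
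\begin{equation}\label{eq:tame}
\wn u_1\lesssim\sigma+(\sigma+r)^\gamma\quad\text{and}\quad\sigma\lesssim1+|\nabla u|,\qquad\text{where }\sigma:=m\,r^{\lambda-1}.
\end{equation}
If $u$ is $m$-tame on $Q_4$, then $DA(\nabla u)$ satisfies the Dini condition uniformly in $m$. To see this, let $\sigma_R:=mR^{\lambda-1}$. Choose $\mu_R=\mu_\infty$ if $\sigma_R\ge1$, and $\mu_R=\mu_0$ otherwise. By~\eqref{eq:flux} and~\eqref{eq:beta}, we can take $d_R\simeq\min\{\sigma_R,1/\sigma_R\}^{\beta\gamma}+R^{\beta\gamma}$. This is summable since $\lambda\ne1$.

\begin{lemma}\label{lem:profile}
There are $\eta_0,S>0$ with the following property. Let $u$ be a solution on $\CC_2$ in a wedge. Suppose that $\|\nabla(u-p\varphi)\|_{L^2(\CC_2)}\le\eta_0m$ and $|f|\le\min\{1,\eta_0m\}$, where $m=|p|>0$. Suppose that $m\ge S$, or that $m\le1/S$ and $\lambda<1$. Then $u$ is $m$-tame on $\{z=0,\ r\le1/4\}$. If $\lambda<1$, then even $\wn u_1\lesssim\sigma$ there.
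\end{lemma}

\begin{proof}
Fix $\eta$ as in (D2) for $\tau=1/8$. Then choose $\Theta$ large, $\eta_0$ small, and finally $S$ large.

\step1 Let $m\ge S$. As long as $s_k\ge\Theta$, we have $\eps_k\lesssim s_k^{1-\beta}$. Hence domination persists, and $p_{k+1}=2^{1-\lambda}p_k(1+\OO(s_k^{-\beta}))$. Thus $|p_k|$ grows or decays geometrically, and the relative errors are summable. This proves
\begin{equation}\label{eq:geom}
s_k\simeq m\,2^{k(1-\lambda)} .
\end{equation}
For the corresponding radii, (D2) gives $\wn u_1\simeq|\nabla u|\simeq\sigma$. If $\lambda<1$, this covers all $k$. If $\lambda>1$, it covers all radii down to one with $\sigma\simeq1$. For smaller radii, Lemma~\ref{lem:middle}(ii) and~\eqref{eq:dg} give $\wn u_1\lesssim\sigma^\gamma$.

\step2 Let $m\le1/S$ and $\lambda<1$. As long as $s_k\le1/\Theta$, induction with the second bound in~\eqref{eq:eps} gives $\eps_k\lesssim(s_k^\beta+\eta_02^{-k})s_k$, domination, and~\eqref{eq:geom}. Let $j$ be the first index with $s_j>1/\Theta$. Then $s_j\le1$, and $j\to\infty$ as $m\to0$.

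Take $S_1\ge2\Theta$ from Lemma~\ref{lem:large} with $S_0=1$. Rescale by $2^{-j}$ and apply Lemma~\ref{lem:middle}(i) with the thresholds $1/\Theta$ and $3S_1$. It yields an index $j'\ge j$ with $j'-j\lesssim1$ and $s_{j'}\ge S_1$. By Lemma~\ref{lem:large}, $u$ is $\eta$-dominated at $j'$, and Step~1 applies from there on. Between $j$ and $j'$, we have $\sigma\simeq1$ and $\wn u_1\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:alt}
The solution of~\eqref{eq:pde} has the following properties.
\begin{itemize}
\item[\rm(i)] For $x\in\overline\Omega\setminus\Sigma$, both $u$ and $A(\nabla u)$ extend holomorphically to the complex ball of radius $c\,r(x)$ about $x$. They are bounded there by $C/r(x)$.
\item[\rm(ii)] Let $\eps_0>0$. Every edge point at distance $d>0$ from the vertices admits a scale $R\in[c(\eps_0)d,d]$ at which the rescaled $u$ is a solution on $\CC_{20}$ in a wedge and satisfies one of the following:
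\begin{itemize}
\item[\rm(a)] $u$ is $m$-tame on $Q_5$ with $1\le m\lesssim1/R$;
\item[\rm(b)] $\lambda<1$, $|f|\le\eps_0$, and $|u|\le\eps_0$ on $Q_1$.
\end{itemize}
The constants in {\rm(a)} may depend on $\eps_0$.
\end{itemize}
\end{proposition}

\begin{proof}
\step1 Suppose that $u$ is $\eta$-dominated at an edge point at scale $R$, with $\eta$ small and $s(R)$ large. Since $\varphi$ does not depend on $z$, Lemma~\ref{lem:profile} applies at scale $R/8$ at all edge points within distance $R/8$. Hence (a) holds at scale $R/160$. The bound $m\lesssim1/R$ follows from~\eqref{eq:tame} and $|\nabla u|\lesssim r^{\nu-1}$.

\step2 We claim that every edge point has a scale $\simeq d$ at which either the slope is bounded or (a) holds. This is clear for $d\gtrsim1$. Otherwise, apply Lemma~\ref{lem:large} in the cone of the nearest vertex, at a scale in $[4d,8d)$. Either the slope is bounded, or it is as large as we wish and $u$ is dominated as strongly as we wish.

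The first mode of the vertex cone is positive and harmonic near the edge point. Hence its first wedge coefficient there is positive. By homogeneity, it is $(\eta/2)$-dominated in the wedge at a scale $\tau d$, with $\tau$ independent of $d$. In the second case, $u$ is therefore $\eta$-dominated at that scale, and Step~1 applies.

\step3 To prove (ii), it remains to treat bounded slope. If $\lambda>1$, then Lemma~\ref{lem:middle}(ii), applied at all nearby edge points, gives (a) with $m=1$. If $\lambda<1$, we apply Lemma~\ref{lem:middle}(i) at a smaller, but comparable, scale. Either the slope is as small as we wish there, and~\eqref{eq:dg} gives (b). Or it is as large as we wish at a comparable scale, and Lemma~\ref{lem:large} and Step~1 give (a).

\step4 We show $\wn u_1\lesssim1+|\nabla u|$ at every $x\notin\Sigma$. If $r(x)$ is comparable to the distance to the vertices, this follows from Lemma~\ref{lem:large} in the vertex cone, (D2), and~\eqref{eq:dg}. Otherwise, apply Step~2 at the nearest edge point. In case (a), use~\eqref{eq:tame}. For bounded slope, use Lemma~\ref{lem:large} in the wedge, (D2), and~\eqref{eq:dg}.

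Consequently, $1+|\nabla u|\simeq\sigma_x:=1+|\nabla u(x)|$ on a ball of radius $c\,r(x)$. The rescaled function $u/\sigma_x$ solves an equation with flux $A(\sigma_x\,\cdot)/\sigma_x$. It satisfies the assumptions of (E3) uniformly in $x$. On a smaller complex ball, $\nabla u$ takes values in $\mathcal D$. This proves (i).
\end{proof}

\section{Holomorphic extension along an edge}\label{sec:ext}

A real function on $Q_R$ is \emph{holomorphic over $D_R$} if it extends holomorphically to $z\in D_R$ for each $x'$. A bound \emph{over $D_R$} is a bound for this extension. We fix an accuracy
\[
\delta=e^{-\Lambda}\quad\text{with}\quad\Lambda\ge2 .
\]
An interval $I=[z_0-\ell,z_0+\ell]$ on an edge of $\Omega$ is \emph{resolved} if the following holds for all $z\in I$ and all $x'$ in the sector with $0<|x'|\le\ell$. For real $|t|<c\ell/\Lambda^2$, the function
\[
t\mapsto(u,A(\nabla u))(x',z+t)
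\]
differs by at most $C\delta|x'|^{-3}$ from a function which is holomorphic and bounded by $C|x'|^{-3}$ on the disc $|t|<c\ell/\Lambda^2$. An interval in rescaled coordinates is called resolved if the original interval is.

The next lemma uses a localized complex translation, in the spirit of the parameter trick of~\cite{angenent}.

\begin{lemma}\label{lem:ext}
Let $\rho\ge0$, and let $\omega=\omega(r)>0$ be nondecreasing. Let $V$ and $G$ be holomorphic over $D_4$, and let
\[
-\diver A_\rho(\nabla U)=f=-\diver(A_\rho(\nabla V)-G)\quad\text{on }Q_4 .
\]
Suppose that $\ba:=DA_\rho(\nabla U)$ satisfies~\eqref{eq:dini}, and that
\begin{itemize}
\item[\rm(H1)] $|U-V|\lesssim\omega$ on $Q_4$ and $\wn G\lesssim\omega/r$ over $D_4$;
\item[\rm(H2)] for $r\ge\rho/4$, we have $\wn V_1\lesssim1$ over $D_4$ and $\omega/r\lesssim1+|\nabla U|$ on $Q_4$.
\end{itemize}
Then the following holds, with constants which depend only on $\mu$, the wedge, and the hidden constants above.
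\begin{itemize}
\item[\rm(i)] Let $\omega/r^{1/2}$ be nonincreasing and $\omega/r\in L^2(Q_4)$. There is $t_0\in(0,1/2]$ such that, for $r<1$, the function $U$ is holomorphic over $D_{t_0}$ with $\wn{U-V}_1\lesssim\omega/r$.
\item[\rm(ii)] Let $\rho=0$, let $\omega/r^\lambda$ be nonincreasing, and let $\omega\lesssim\omega(1)r^{1/2}$. For $x\in Q_{1/2}$, the function $t\mapsto(U,A(\nabla U))(x+te_z)$ is within $C\delta(1+\omega(1))r^{-2}$ of a function which is holomorphic and bounded by $C(1+\omega(1))/r$ for $|t|<c/\Lambda^2$.
\end{itemize}
\end{lemma}

\begin{proof}
\step1 Put $w:=U-V$. Where the flux is nonlinear, (E2) and (H1)--(H2) give $\wn{\nabla U}\lesssim1+\omega/r\lesssim1+|\nabla U|$. The decay of $D^2A$ thus yields $\wn\ba\lesssim1$. Moreover, $\wn w_1\lesssim\omega/r$ on $Q_{7/2}$. Where the flux is nonlinear and $\omega/r\ge1$, this is the triangle inequality. Elsewhere, $w$ solves $\diver(\bar\ba\nabla w+G)=0$ with $\bar\ba:=\int_0^1DA_\rho(\nabla V+s\nabla w)\,ds$ and $\wn{\bar\ba}\lesssim1$, and (E2) applies.

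\step2 Let $\chi$ be a smooth cut-off which equals $1$ near $\overline{Q_1}$ and vanishes outside $Q_2$. Put $\Phi_t(x):=x+t\chi(x)e_z$, $J_t:=\det D\Phi_t$, $M_t:=D\Phi_t^{-T}$, and $g_t:=(\nabla V)\circ\Phi_t$. Define
\[
\mathcal F_t(\xi):=J_tM_t^T\big[A_\rho(g_t+M_t\xi)-A_\rho(g_t)+G\circ\Phi_t\big].
\]
For small real $t$, the map $\Phi_t$ is a diffeomorphism of $Q_4$ which preserves $x'$. By a change of variables, $v_t:=w\circ\Phi_t-w\in H^1_0(Q_4)$ satisfies $\diver\mathcal F_t(\nabla w+\nabla v_t)=0$.

Let $X$ and $Y$ be the complex Banach spaces with the norms $\sup_{Q_3}r\wn v_1/\omega$ and $\sup_{Q_3}r\wn g/\omega$. Let $t\in\C$ and $v\in X$ be small. Where the flux is nonlinear, (H2) and Cauchy's estimates give $g_t=\nabla V+\OO(|t|)$ and
\[
|g_t+M_t(\nabla w+\nabla v)-\nabla U|\lesssim(|t|+\|v\|_X)(1+|\nabla U|).
\]
So both arguments of $A_\rho$ lie in $\mathcal D$. Their flux difference is bounded in $Y$. This follows from the mean value formula where $\omega/r$ is small, and from the Lipschitz continuity of $A$ elsewhere. Hence
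\[
\mathcal R(t,v):=\mathcal F_t(\nabla w+\nabla v)-\mathcal F_0(\nabla w)-\ba\nabla v
\]
is a bounded holomorphic map from a fixed ball of $\C\times X$ to $Y$. It satisfies $\mathcal R(0,0)=0$ and $D_v\mathcal R(0,0)=0$. Cauchy's estimates yield
\begin{equation}\label{eq:R}
\|\mathcal R(t,0)\|_Y\lesssim|t|,\qquad\|D_v\mathcal R(t,v)\|_{X\to Y}\lesssim|t|+\|v\|_X .
\end{equation}

\step3 Let $0\le\chi_1\le1$ be a smooth cut-off which equals $1$ on $Q_2$ and vanishes outside $Q_{5/2}$. In case (i), put $\psi:=\chi_1$ and $\Lambda':=1$. In case (ii), put $\psi:=\chi_1\theta(r/\delta^P)$ and $\Lambda':=\Lambda$, with a large constant $P$.

For $g\in Y$, let $\mathcal Sg\in H^1_0(Q_4)$ solve $\diver(\ba\nabla\mathcal Sg+\psi g)=0$. Lemma~\ref{lem:green}(ii) and (E2) give $\|\mathcal S\|_{Y\to X}\lesssim\Lambda'$. Indeed, the terms with $R\le r$ sum to $\OO(\omega(r))$. In case (i), so do the others, since $\lambda>1/2$. In case (ii), there are $\OO(\Lambda)$ others, each at most $C\omega(r)$.

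Let $|t|\le c/\Lambda'^2$. By~\eqref{eq:R}, the map $v\mapsto\mathcal S\mathcal R(t,v)$ is a contraction on a ball of radius $c'/\Lambda'$ in $X$. Its fixed point $v(t)$ is holomorphic in $t$ and real for real $t$.

\step4 Let $t$ be real. The flux $\xi\mapsto(1-\psi)\ba\xi+\psi(\mathcal F_t(\nabla w+\xi)-\mathcal F_0(\nabla w))$ is uniformly strongly monotone. It is divergence free at $\nabla v(t)$. At $\nabla v_t$, it is divergence free up to the field $(\chi_1-\psi)\mathcal R(t,v_t)$, because $\mathcal R(t,v_t)$ vanishes outside $Q_2$.

In case (i), this gives $v(t)=v_t$. In case (ii), it gives
\[
\|\nabla(v(t)-v_t)\|_{L^2(Q_4)}\lesssim\|\omega/r\|_{L^2(Q_3\cap\{r<\delta^P\})}\lesssim\omega(1)\,\delta^{P/2}.
\]
Both functions are bounded in $X$. For large $P$, interpolation on $W_x$ therefore bounds their difference and its gradient by $C\delta\,\omega(1)r^{-2}$.

Finally, $U(x+te_z)=V(x+te_z)+w(x)+v_t(x)$ near $\overline{Q_1}$. Replacing $v_t$ by $v(t)$ makes the right-hand side holomorphic in $t$. Its gradient lies in $\mathcal D$ where the flux is nonlinear. This proves both claims.
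\end{proof}

In case (a) of Proposition~\ref{prop:alt}, we apply Lemma~\ref{lem:ext}(ii) with $U=u$, $V=0$, and $G=e_z\int_0^zf$. We take $\omega=mr^\lambda$ if $\lambda<1$, and $\omega=r+mr^\lambda$ if $\lambda>1$. This shows:
\begin{equation}\label{eq:casea}
\text{In case (a), the rescaled interval $[-1/4,1/4]$ is resolved.}
\end{equation}

\section{Zeros of the edge intensity}\label{sec:zeros}

This section treats case (b) and proves our regularity result.

\begin{theorem}\label{thm:reg}
There are $C,C_1>0$ such that, for every $\Lambda\ge2$, the points of $\Sigma$ at distance at least $e^{-\Lambda}$ from the vertices are covered by at most $C\Lambda^{C_1}$ resolved intervals.
\end{theorem}

\subsection{Flat solutions}
Let $\CC$ be a wedge with $\lambda<1$, and put $\gamma_1:=(1+\beta/2)\gamma$. To $M\in(0,1)$, we associate the radius $\rho\le M$ given by
\[
M\rho^{\lambda-1}=\rho^\gamma .
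\]
A solution $u$ is \emph{$M$-flat with intensity $h$} if there are $V$ and $h=h(z)$, both holomorphic over $D_1$, such that
\begin{itemize}
\item[\bf(F1)] $-\diver A_\rho(\nabla V)=f$ on $Q_1$;
\item[\bf(F2)] $|h|\le M$ and $\wn{V-h\varphi}_1\le C_\star r^{\gamma_1}$ over $D_1$;
\item[\bf(F3)] $|u-V|\le\rho^{1+\gamma_1}$ on $Q_1$.
\end{itemize}
The constant $C_\star$ is fixed in the next proposition, which contains the superlinear gain.

\begin{proposition}\label{prop:zoom}
There are $C_\star,K\ge1$ and $\ell_0,\vartheta,M_0>0$ with the following property. Let $u$ be $M$-flat with $M\le M_0$. Let $z_0\in[-1/4,1/4]$, $M^{4\vartheta}\le\ell\le\ell_0$, and $M^{1+4\vartheta}\le\tau\le M$. Suppose that $|h|\le\tau$ on $D:=D(z_0,K\ell)$.
\begin{itemize}
\item[\rm(i)] After rescaling about $z_0$ by $\ell$, the solution is $M'$-flat with $M':=2\ell^{\lambda-1}\tau$. Its intensity $h_1$ satisfies
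\begin{equation}\label{eq:gain}
|\ell^{1-\lambda}h_1(\zeta)-h(z_0+\ell\zeta)|\le M^{1+5\vartheta}\quad\text{for all }\zeta\in D_1 .
\end{equation}
This also holds with $h=0$ if flatness is replaced by $|f|\le\rho^2$ and $|u|\le\rho^2$ on $Q_1$.
\item[\rm(ii)] If also $|h|\ge\tau/2$ on $D$, then $[z_0-\ell,z_0+\ell]$ is resolved.
\end{itemize}
Moreover, $[-1/8,1/8]$ is resolved for every $M$-flat solution with $M\le\delta/4$.
\end{proposition}

\begin{proof}
We write $X\preceq Y$ for $X\le CM^{-C\vartheta}Y$, with $C$ independent of $\vartheta$. The constants $\vartheta$ and then $M_0$ are chosen last. Thus, for each of the finitely many pairs $a'<a$ below, $X\preceq\rho^a$ implies that $X/\rho^{a'}$ is as small as we wish.

Put $K:=12/t_0$, where $t_0$ is found in Step~2. Rescale so that $D$ becomes $D_6$, and keep the names $u,V,h$. In these coordinates, let $\rho_1$ be the truncation radius of $V$. Let $\rho_2$ be $t_0/2$ times the radius associated with $M'$, and put $\rho_3:=\min\{\rho_1,\rho_2\}/8$. Then $\rho\preceq\rho_j\preceq\rho$ and $|h|\preceq M$.

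Rescaling multiplies the constant in (F2) by $(K\ell/6)^{\gamma_1}$. For small $\ell_0\le1/(4K)$, we thus have, over $D_5$ and with a small $c$,
\begin{equation}\label{eq:V}
\wn{V-h\varphi}_1\le c\,r^{\gamma_1},\qquad\wn V_1\le c\,r^{\gamma/2}\ \text{ for }r\ge\rho_3,\qquad\wn V_1\preceq\rho^\gamma\ \text{ for }\rho_3\le r\preceq\rho .
\end{equation}
By (F2)--(F3), $|u|\preceq\rho^{1+\gamma}$ for $r\preceq\rho$. Caccioppoli's inequality and~\eqref{eq:flux}--\eqref{eq:beta} give
\begin{equation}\label{eq:tube}
|B(\nabla u)|\lesssim|\nabla u|^{1+\beta}\preceq\rho^{\gamma(1+\beta)}(r/\rho)^{\nu/2-1}\quad\text{on }Q_5\text{ for }r\preceq\rho .
\end{equation}

\step1 Let $U$ solve $-\diver A_{\rho_2}(\nabla U)=f$ on $Q_5$ with $U=u$ on $\partial Q_5$. Then $u-U$ solves a linear equation as in Lemma~\ref{lem:green}, with the field $(1-\theta(r/\rho_2))B(\nabla u)$. Part (i) of that lemma and~\eqref{eq:tube} yield
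\[
|u-U|\preceq\rho^{1+\gamma(1+\beta)} .
\]
Since $\gamma(1+\beta)>\gamma_1$, the function $U$ satisfies (F1) and (F3) for $M'$ after the remaining rescaling by $t_0/2$.

\step2 We have $|U-V|\preceq\rho^{1+\gamma_1}$. The difference is harmonic for $r<4\rho_3$ and hence decays like $r^\lambda$ there. Therefore, on $Q_4$,
\[
|U-V|\le\omega:=E\min\{1,r/\rho\}^{1/2}\qquad\text{with}\quad\rho^{1+\gamma_1}\le E\preceq\rho^{1+\gamma_1}.
\]
The field $G:=A_{\rho_2}(\nabla V)-A_{\rho_1}(\nabla V)$ is holomorphic over $D_4$ and supported where $\rho\preceq r\preceq\rho$. By~\eqref{eq:V}, $\wn G\preceq\rho^{3\gamma}$, and so $\wn G\le\omega/r$. For $r\ge\rho_2/4$, we have $\omega/r\le1$, and (E2) gives $|\nabla U|\lesssim r^{\gamma/2}$. Hence~\eqref{eq:dini} holds with $d_R\simeq R^\gamma$.

Thus Lemma~\ref{lem:ext}(i) applies, with constants independent of $C_\star$ and $K$. It provides $t_0$ and shows that $U$ is holomorphic over $D_{t_0}$. Over this disc,
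\begin{equation}\label{eq:UV}
|U-V|\preceq\rho^{1+\gamma_1},\qquad\wn U_1\lesssim r^{-1/2},\qquad\wn U_1\le2c\,r^{\gamma/2}\ \text{ for }r\ge\rho_2/4 .
\end{equation}

\step3 The equation for $U$ extends to complex $z$. Fix $\zeta\in D_{3t_0/4}$ and bound all $z$-derivatives by Cauchy's estimates. On the plane sector, $v:=U(\cdot,\zeta)$ then solves $-\Delta v=\diver G'+g$ with $\wn{G'}\lesssim r^{3\gamma/2}$ and $|g|\lesssim1$.

The recursion~\eqref{eq:rec} also holds in the sector, with $\lambda_2=2\lambda$ and $\eps_k\lesssim2^{-k\gamma_1}$. Since $\gamma_1<2\lambda-1$, it gives $e_k\lesssim2^{-k\gamma_1}$. Since $\lambda<1$, the numbers $2^{k(\lambda-1)}p_k$ converge with error $\OO(2^{-k(1+\gamma_1-\lambda)})$. Hence there is $\widetilde h(\zeta)$ such that $v-\widetilde h(\zeta)\varphi$ has slope $\OO(R^{\gamma_1})$ at every scale $R$. Local boundedness and (E2) give
\[
\wn{v-\widetilde h(\zeta)\varphi}_1\lesssim r^{\gamma_1}\quad\text{for }r\le1/2 .
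\]
The function $\widetilde h$ is holomorphic, as it is the uniform limit of $U/\varphi$ along the bisector. Cauchy's estimates bound the $z$-derivative of the remainder. After rescaling by $t_0/2$, this gives the second bound in (F2) with a constant that does not depend on $C_\star$. We take this constant as $C_\star$.

Evaluate $U-V$ on the bisector at $r=\rho$. By~\eqref{eq:V} and~\eqref{eq:UV},
\[
|\widetilde h-h|\preceq\rho^{1+\gamma_1-\lambda}=M\rho^{\gamma_1-\gamma}.
\]
This implies~\eqref{eq:gain}, and hence $|h_1|\le M'$.

For the variant in (i), repeat Steps~1--3 with $V=0$, $h=0$, $\rho_1=\rho$, and $G=e_z\int_0^zf$. Then $\wn G\lesssim\rho^2\lesssim\omega/r$. For $r<4\rho_3$, we now have $|\Delta U|\lesssim\rho^2$, and~\eqref{eq:rec} still gives the decay used in Step~2.

\step4 We prove (ii). Let $m:=\sup_{D_6}|h|$, so that $|h|\simeq m$ and $M\preceq m\preceq M$. Consider an edge point $|z|\le9/2$. On the ball of radius $4\rho$ about it, $|u-h(z)\varphi|\preceq\rho^{1+\gamma_1}$. This difference solves $-\mu_0\Delta(u-h(z)\varphi)=f+\diver B(\nabla u)$. By Caccioppoli's inequality and~\eqref{eq:tube}, its slope at scale $2\rho$ is $\preceq\rho^{\gamma_1}$.

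On the other hand, $\rho^\gamma\preceq m\rho^{\lambda-1}\preceq\rho^\gamma$. Hence Lemma~\ref{lem:profile} applies at scale $\rho$. With $\sigma=mr^{\lambda-1}$, it gives $\wn u_1\lesssim\sigma\lesssim1+|\nabla u|$ for $r\le\rho/4$. For $r\ge\rho/8$, we have $\sigma\le1$ and $|u-V|\le mr^\lambda$. Together with~\eqref{eq:V} and (E2), this shows that $u$ is $m$-tame on $Q_4$.

Put $V_0:=V-h\varphi$ and $\omega:=mr^\lambda$. Since $r^{\gamma_1}\le\sigma$ for $r\preceq\rho$, we have $|u-V_0|\lesssim\omega$ on $Q_4$. With $\theta_1:=\theta(r/\rho_1)$, the field
\[
G:=A(\nabla V_0)-A_{\rho_1}(\nabla V)=-\mu_0\nabla(h\varphi)+(1-\theta_1)B(\nabla V_0)+\theta_1\big(B(\nabla V_0)-B(\nabla V)\big)
\]
satisfies $\wn G\lesssim\sigma$ over $D_4$. Now Lemma~\ref{lem:ext}(ii), applied to $u$, $V_0$, and $G$, proves (ii).

\step5 Finally, let $M\le\delta/4$, and return to the coordinates of (F1)--(F3). For $r\ge\delta\ge4\rho$, both $u$ and $V$ solve the untruncated equation and have bounded $\wn\cdot_1$. Hence (E2) gives $\wn{u-V}_1\lesssim\delta/r$. Moreover, $\nabla V(x+te_z)\in\mathcal D$ for $|t|\le c$. So $(V,A(\nabla V))$ is the required holomorphic function. For $r<\delta$, the zero function will do, since $|u|+|\nabla u|\lesssim|x'|^{-1}\le\delta|x'|^{-2}$ in the original coordinates.
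\end{proof}

\subsection{Counting the intervals}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
\step1 A \emph{node} is a rescaling of $u$ which is $M$-flat for some $M\le M_0$, together with its intensity $h$. Its interval is $[-1/8,1/8]$ in its own coordinates, and we write $N:=\log(1/M)$.

Apply Proposition~\ref{prop:alt}(ii) with a small $\eps_0$. In case (a), use~\eqref{eq:casea}. In case (b), the variant of Proposition~\ref{prop:zoom}(i) gives a node with a fixed small $M$. In both cases, the interval has length $\gtrsim d$, so that $\OO(\Lambda)$ such intervals cover the set in question. It thus suffices to cover the interval of one such node by polynomially many resolved intervals.

We use a large $P\ge2K$ and a small dyadic $\ell_1\le\min\{\ell_0,1/(36P)\}$. Both are fixed in Step~6 and depend only on $K$ and $\ell_0$. Afterwards, we choose $\eta\in(0,\vartheta)$ small, and finally we decrease $M_0$.

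A node is \emph{fast} if $\sup_{D_{1/2}}|h|\le M^{1+\eta}$, and \emph{slow} otherwise. The \emph{weight} of a fast node is $N$. The weight of a slow node is the number $Z$ of zeros of $h$ in $D_{3/4}$, counted with multiplicity. We show the following claim.

\smallskip
\emph{The interval of a node of weight $W$ is covered by $\OO(N^3)$ resolved intervals and by the intervals of further nodes, its children. Each child satisfies $N'\ge(1+\eta/2)N$. The number of children and their total weight are at most $C_2W$.}

\step2 Consider a slow node. By Jensen's formula, $Z\lesssim\eta N$. Divide $h/M$ by the Blaschke factors of $D_1$ for the zeros $\zeta_1,\dots,\zeta_Z$. The quotient is bounded by one and has no zeros in $D_{3/4}$. Its modulus exceeds $e^{-\eta N}$ somewhere in $D_{1/2}$. Harnack's inequality yields
\begin{equation}\label{eq:factor}
|h(\zeta)|=Me^{\psi(\zeta)}\prod_{i=1}^Z|\zeta-\zeta_i|\quad\text{on }D_{1/2},\qquad Z+|\psi|+|\nabla\psi|\le C\eta N,
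\end{equation}
with an absolute constant $C$. In particular, every node has weight $\lesssim N$.

\step3 For a fast node, apply Proposition~\ref{prop:zoom}(i) with $\ell=\ell_0$ and $\tau=M^{1+\eta}$ at $\OO(1)$ points $z_0$. The children satisfy $(1+\eta/2)N\le N'\le2N$. This proves the claim for fast nodes. From now on, the node is slow.

\step4 For a dyadic subinterval $J$ of $[-1/8,1/8]$ with center $z_J$, put $\ell_J:=4|J|$ and $D_J:=D(z_J,P\ell_J)$. Let $Z_J$ be the number of zeros in $D_J$. Start from the intervals with $\ell_J=\ell_1$, and bisect until one of the following holds:
\[
\text{(I)}\quad Z_J=0;\qquad\qquad\text{(II)}\quad Z_J\ge1\quad\text{and}\quad\sup_{4D_J}|h|\le M^{1+\vartheta}.
\]
If $J$ is bisected, then $4D_J$ contains a zero and a point with $|h|>M^{1+\vartheta}$. Since $|h'|\lesssim M$, this forces $\ell_J\gtrsim M^\vartheta$. So the process stops after $\OO(N)$ levels, with all $\ell_J\ge M^{2\vartheta}$. At most $\OO(Z)$ intervals per level are bisected. Hence there are $\OO(N^2)$ final intervals. Each satisfies
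\begin{equation}\label{eq:lower}
\sup_{D(z_J,\ell_J/2)}|h|\ge M^{1+2\vartheta}.
\end{equation}
Indeed, for $\ell_J=\ell_1$, the supremum is at least $Me^{-C\eta N}(\ell_1/2)^Z$ by~\eqref{eq:factor}. Otherwise, the parent of $J$ was bisected, so that $|h|>M^{1+\vartheta}$ somewhere in $D(z_J,9P\ell_J)$. By~\eqref{eq:factor} and Bernstein's growth bound for polynomials, passing to the smaller disc costs at most the factor $(18P)^Ze^{C\eta N}\le M^{-\vartheta}$.

\step5 Let $J$ be of type (I). On $D(z_J,\ell_J)$, formula~\eqref{eq:factor} gives $|\nabla\log|h||\lesssim\eta N/\ell_J$. With~\eqref{eq:lower}, we get $|h|\ge M^{1+3\vartheta}$ there. Moreover, $|h|$ varies at most by a factor of two on discs of radius $\ell_J/N$ centered in $J$. Proposition~\ref{prop:zoom}(ii) with $\ell=\ell_J/(KN)$ covers $J$ by $\OO(N)$ resolved intervals.

\step6 Let $J$ be of type (II). Proposition~\ref{prop:zoom}(i) with $\ell=\ell_J$ and $\tau:=\sup_{D(z_J,K\ell)}|h|$ gives a child with interval $J$. We have $M^{1+2\vartheta}\le\tau\le M^{1+\vartheta}$. Since $D_J$ contains a zero, also $\tau\lesssim M\ell$. Therefore
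\[
M^{1+2\vartheta}\le M'=2\ell^{\lambda-1}\tau\lesssim M^{1-\lambda}\tau^\lambda\le M^{1+\lambda\vartheta},
\]
and so $(1+\eta/2)N\le N'\le2N$. We show that the child has weight $\lesssim Z_J$.

Suppose that the child is slow. Put $a_i:=|\zeta_i-z_J|/\ell$. The mean of $\log(|t-a_i|/(1+a_i))$ over $t\in(3/4,1)$ is bounded below by an absolute constant. By~\eqref{eq:factor}--\eqref{eq:lower}, there is thus $t\in(3/4,1)$ with
\[
|h|\ge e^{-C\eta N}M^{1+2\vartheta}\ge M^{1+3\vartheta}\quad\text{on }\partial D(z_J,t\ell).
\]
By~\eqref{eq:gain} and Rouch\'e's theorem, $h_1$ has at most $Z_J$ zeros in $D_{3/4}$.

Suppose that the child is fast. Then~\eqref{eq:gain} gives $\sup_{D(z_J,\ell/2)}|h|\le3\tau M^\eta$. We compare this with $\tau$ by means of~\eqref{eq:factor}. The zeros in $D_J$ account for at most the factor $(2K)^{Z_J}$. Each other zero accounts for at most $1+CK/P$, and $\psi$ varies by at most $CK\ell_1\eta N$. Hence
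\[
\eta N-\log3\le Z_J\log(2K)+CK(P^{-1}+\ell_1)\,\eta N
\]
with an absolute constant $C$. We fix $P$ and $\ell_1$ such that $CK(P^{-1}+\ell_1)\le1/2$. This gives $N'\le2N\lesssim Z_J$.

\step7 Let $J,J'$ be of type (II) with $D_J\cap D_{J'}\ne\emptyset$. If $\ell_{J'}\le\ell_J/4$, then the parent $J''$ of $J'$ satisfies $4D_{J''}\subset4D_J$, and it would not have been bisected. So the two lengths differ at most by a factor of two. As the intervals do not overlap, the discs $D_J$ of type (II) have bounded overlap. Thus $\sum_JZ_J\lesssim Z$. Together with $Z_J\ge1$ and Step~6, this proves the claim.

\step8 Apply the claim recursively, and stop at nodes with $N\ge\Lambda+2$. Their intervals are resolved by the last assertion of Proposition~\ref{prop:zoom}. Since $N$ grows geometrically, there are $\OO(\log\Lambda)$ generations. Generation $j$ has $\OO(C_2^j)$ nodes, and each node contributes $\OO(\Lambda^3)$ resolved intervals. The total is polynomial in $\Lambda$.
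\end{proof}

\section{Exponential approximability}\label{sec:approx}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Put $\eps:=2^{-k}$ and $\Lambda:=Pk$ with a large constant $P$. We call $T$ an \emph{edge tetrahedron} if $[x_0,x_1]\subset\Sigma$. On an edge tetrahedron, $r\simeq|x'|\simeq y_1y_2$. On all others, $r\gtrsim y_1$.

\step1 Split each interval from Theorem~\ref{thm:reg} into $\OO(\Lambda^2)$ parts $I_i=[z_i-\ell_i,z_i+\ell_i]$, so that the holomorphic approximants exist on $D(z_i,4\ell_i)$. Start from $\GG_k$. Bisect an interval $S\subset[\eps,1]$ with $|S|>\eps^2$ whenever, for some edge tetrahedron, the segment $F_T(S,0,0)$ meets no $I_i$ with $c\,\ell_i\ge|S|$. Here $c$ is small. Let $\PP^\star$ be the result.

The segment of a bisected interval $S$ meets some $I_i$ with $c\,\ell_i<|S|$. So each $I_i$ accounts for $\OO(1)$ bisections per level. There are at most $2k$ levels, and hence $\#\PP^\star\lesssim k^{C_1+3}$.

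\step2 Consider a box $S\times S'\times[0,1]$ with $S\in\PP^\star$, $S'\in\GG_k$, and $y_1,y_2\ge\eps$. We claim that, on each coordinate segment of the box, $(u,A(\nabla u))\circ F_T$ is approximated by polynomials of degree $q$ with error
\begin{equation}\label{eq:line}
\OO\big(q^2\eps^{-6}(e^{-cq}+e^{-\Lambda})\big).
\end{equation}
The image of the segment is straight, and $r\gtrsim\eps^2$ on it. If its length is $\lesssim r$, the claim follows from Proposition~\ref{prop:alt}(i) and Bernstein's approximation theorem. This covers the directions $y_2$ and $y_3$. It covers the direction $y_1$ if $T$ is not an edge tetrahedron or if $|S|\le\eps^2$.

Otherwise, $F_T(S,0,0)$ meets some $I_i$ with $|S|\le c\,\ell_i$, and only the case $|x'|\le c\,\ell_i$ remains. The segment lies on a ray from $x_0$. It is therefore contained in a rectangle, which is the product of a radial segment of length $\lesssim r$ and $[z_i-2\ell_i,z_i+2\ell_i]$. In the radial direction, we use Proposition~\ref{prop:alt}(i). In the direction $z$, we use the holomorphic approximants. Tensor Chebyshev interpolation on the rectangle proves~\eqref{eq:line}.

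\step3 Let $\Pi u$ be the tensor interpolant of degree $q$ at the Chebyshev--Lobatto points, except that we interpolate linearly on $[0,\eps]$ in $y_1$ and in $y_2$. Its restriction to a face of the cube depends only on the values of $u$ on that face. Hence $\Pi u\in\XX_n(\PP^\star)$ for $n\ge\max\{q,k\}$.

For any $P'$, we can choose $P$ and $q\simeq k$ such that~\eqref{eq:line} gives $|u-\Pi u|\lesssim\eps^{P'}$ on the boxes of Step~2. The side lengths of these boxes are at least $\eps^2$. By Proposition~\ref{prop:alt}(i) and Markov's inequality, the second $y$-derivatives of both functions are $\OO(\eps^{-C})$ there, with $C$ independent of $P'$. For large $P'$, interpolation of derivatives and~\eqref{eq:duffy} yield $|\nabla(u-\Pi u)|\lesssim\eps$. The interpolant of $A(\nabla u)$ also has error $\OO(\eps)$ on these boxes.

\step4 It remains to treat the layer where $y_1<\eps$ or $y_2<\eps$. From $|\nabla u|\lesssim r^{\nu-1}$, we get
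\[
|\partial_1\widehat u|\lesssim(y_1y_2)^{\nu-1},\qquad|\partial_2\widehat u|\lesssim y_1^\nu y_2^{\nu-1},\qquad|\partial_3\widehat u|\lesssim(y_1y_2)^\nu .
\]
On $y_2=0$, either $\widehat u=0$ or $|\partial_1\widehat u|\lesssim y_1^{\nu-1}$. One-dimensional interpolation is stable in $L^\infty$ and in the Lipschitz seminorm, up to a power of $q$. On $[0,\eps]$, the derivative of the interpolant is the mean of the derivative. With $\bar y_j:=\max\{y_j,\eps\}$, formula~\eqref{eq:duffy} therefore gives
\[
|\nabla\Pi u|\lesssim q^C(\bar y_1\bar y_2)^{\nu-1}.
\]
The integral of $(y_1y_2)^{2\nu-2}y_1^2y_2$ over the layer is $\OO(\eps^{2\nu})$. So $\nabla u$, $A(\nabla u)$, and $\nabla\Pi u$ have $L^2$ norm $\OO(q^C\eps^\nu)$ there. We approximate the flux by zero in the layer, and the theorem follows.
\end{proof}

\section{Exponential convergence of the adaptive algorithm}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
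\step1 Put $E_\ell:=\|\nabla(u-u_\ell)\|$. Let $\Delta_\ell$ be the difference between the energies of $u_\ell$ and $u$, where the energy of $v$ is $\int_\Omega(\frac12\int_0^{|\nabla v|^2}\mu-fv)$. As in~\cite{ghps,hpw}, Taylor's formula and (M1) give
\begin{equation}\label{eq:energy}
\frac\alpha2E_\ell^2\le\Delta_\ell\le\frac L2E_\ell^2,\qquad\Delta_{\ell+1}\le\Delta_\ell-\frac{\alpha}{2L^2}\|\nabla w_\ell\|^2 .
\end{equation}
In particular, $E_\ell\lesssim1$, and we may assume that $n$ is large.

Apply Theorem~\ref{thm:approx} with $k=\lfloor n^\kappa\rfloor$. For small $\kappa\in(0,1)$, we have $\#\PP^\star\le n$ and $2k<n$. Let $\eps:=Ce^{-bk}$ be the resulting bound and $v^\star$ the best approximation. Let $\UU$ be the set of dyadic intervals which are bisected in the construction of $\PP^\star$. Then $\#\UU<n$, and every other dyadic interval lies in an element of $\PP^\star$. For non-overlapping intervals outside $\UU$, we therefore have
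\begin{equation}\label{eq:outside}
\sum_S\osc(S,A(\nabla u_\ell))^2\le(LE_\ell+\eps)^2 .
\end{equation}

\step2 Let $S\in\PP_{\ell+1}\cap\UU$. Its level is less than $n$, and it belongs to none of the sets $\MM_j$. The largest dyadic $S'\supseteq S$ outside these sets was discarded in step (i) of the algorithm. So $n^7$ intervals of its level have at least its oscillation, and at least half of them lie outside $\UU$. By~\eqref{eq:outside} and $\#\UU<n$,
\begin{equation}\label{eq:inside}
\sum_{S\in\PP_{\ell+1}\cap\UU}\osc(S,A(\nabla u_\ell))^2\le2n^{-6}(LE_\ell+\eps)^2 .
\end{equation}

\step3 For $g\in H^1(0,1)$, define a continuous piecewise polynomial $Jg$ of degree $n$ on $\PP_{\ell+1}^\sharp$ as follows. Put $Jg(0):=g(0)$. At the right endpoint of an element $S$, take the value of the $L^2(S)$-projection of $g$ onto the polynomials of degree $n$. On each $S$, require that $g-Jg$ is orthogonal to the polynomials of degree $n-2$.

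Let $S^+$ be the union of $S$ and its left neighbor. The endpoint values on $S$ are bounded by $Cn|S|^{-1/2}\|g\|_{L^2(S^+)}$. They are matched by the two highest Legendre polynomials, whose norms are $\simeq(|S|/n)^{1/2}$. Together with Markov's and Poincar\'e's inequalities, this gives
\begin{equation}\label{eq:J}
\|Jg\|_{L^2(S)}\lesssim n^{1/2}\|g\|_{L^2(S^+)},\qquad\|(Jg)'\|_{L^2(S)}\lesssim n^{5/2}\|g'\|_{L^2(S^+)}
\end{equation}
for all elements but the first.

Apply $J$ in the variable $y_1$ to $e:=v^\star-u_\ell$. The function $e$ is polynomial in $y_1$ on every interval of level $n$. Hence $Je=e$ at all nodes of $\PP_{\ell+1}$ and on the first two elements of $\PP_{\ell+1}^\sharp$. It follows that $Je=e$ also on $\Omega_S$ for all $S\in\PP_{\ell+1}\setminus\UU$.

The values at $y_1\in\{0,1\}$ are kept, and all other faces of the cube consist of whole $y_1$-lines. Thus $Je\in\XX_n(\PP_{\ell+1}^\sharp)$. Beyond the first two elements, $y_1$ is comparable to a constant on $S^+$. Since $J$ commutes with $\partial_2$ and $\partial_3$, we infer from~\eqref{eq:duffy} and~\eqref{eq:J} that
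\begin{equation}\label{eq:stab}
\|\nabla Je\|\lesssim n^{5/2}\|\nabla e\|\le n^{5/2}(E_\ell+\eps).
\end{equation}

\step4 Define the residual ${\rm res}(v):=\int_\Omega(fv-A(\nabla u_\ell)\cdot\nabla v)$, and put $v:=e-Je$. The transformed gradient has the form
\[
|\det DF_T|\,(\nabla v)\circ F_T=y_1^2\,b_1\partial_1\widehat v+y_1(b_2\partial_2\widehat v+b_3\partial_3\widehat v),
\]
where the vectors $b_j$ do not depend on $y_1$. We integrate by parts in $y_1$ and use the orthogonality from Step~3. This gives $\int_{\Omega_S}\tau\cdot\nabla v=0$ for all $S\in\PP_{\ell+1}$ and all $\tau$ admitted in the definition of $\osc$.

In the same way, we may subtract from $f\circ F_T$ a polynomial of degree $n-4$ in $y_1$. The remainder is $\OO(e^{-cn})$, which is at most $n^{-3}\eps$ for large $n$. By~\eqref{eq:inside} and~\eqref{eq:stab},
\[
|{\rm res}(e-Je)|\lesssim n^{-3}(E_\ell+\eps)\,\|\nabla(e-Je)\|\lesssim n^{-1/2}(E_\ell+\eps)^2 .
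\]

\step5 By (M1), ${\rm res}(e)\ge\alpha E_\ell^2-L\eps E_\ell$. Suppose that $E_\ell\ge(4L/\alpha)\eps$. For large $n$, Step~4 then gives ${\rm res}(Je)\ge\alpha E_\ell^2/2$. Since ${\rm res}(Je)=\int_\Omega\nabla w_\ell\cdot\nabla Je$, the bound~\eqref{eq:stab} shows $\|\nabla w_\ell\|\gtrsim n^{-5/2}E_\ell$. By~\eqref{eq:energy},
\[
\Delta_{\ell+1}\le(1-cn^{-5})\Delta_\ell .
\]
Either this contraction holds in all $n^7$ steps, or $E_\ell\lesssim\eps$ for some $\ell$. Since the energy never increases, both cases lead to
\[
\|\nabla(u-u_{hp})\|\lesssim\eps+e^{-cn^2}\lesssim\exp(-b\,n^\kappa).\qedhere
\]
\end{proof}

\section{Conclusions}

For analytic data and a saturating nonlinearity, the Dirichlet problem~\eqref{eq:pde} can be solved on every Lipschitz polyhedron with polylogarithmically many degrees of freedom and linear Poisson solves. The resulting convergence is faster than every algebraic rate. Compared with the linear theory, the meshes need one additional ingredient, namely a solution-dependent partition along the edges. An adaptive loop with Picard linearization finds it.

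Several questions remain open. We do not know whether finitely many points per edge, independent of the accuracy, carry all additional singularities, nor whether the exponent $1/5$ of the linear theory~\cite{ssw,ss} can be reached. Our proof uses the Dirichlet condition, in particular through $\lambda>1/2$ at edges and $\lambda_2>1$, and it uses that $\mu$ is scalar and independent of $x$. Finally, we have not analyzed numerical quadrature.

\end{document}
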